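\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,enumerate,amsthm}
\usepackage{hyperref}
\usepackage[abbrev]{amsrefs}

\swapnumbers \theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\im}{im}

{\catcode`@=11\global\let\c@equation=\c@theorem}

\begin{document}

\title{The Davis--Okun conjecture for Coxeter groups, and connectivity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Davis and Okun on the $L^2$-Betti numbers of right-angled Coxeter groups whose nerve is a closed surface, and we compute the mod $2$ $L^2$-Betti numbers of every Coxeter group whose nerve is a closed manifold.
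More generally, for groups which virtually embed in right-angled Artin groups, we prove that the $L^2$-Betti numbers vanish in half of the range in which mod $2$ cohomology with compact supports vanishes.
\end{abstract}

The strong Atiyah conjecture restricts the values of $L^2$-Betti numbers, but does not determine them.
Linnell, Okun and Schick \cite{LOS} proved it for right-angled Artin and Coxeter groups, and it is now known for all Coxeter groups \cite{HMV}*{Corollary A.4}.
One of its intended uses is to compute the $L^2$-Betti numbers of these groups.
For right-angled Artin groups there is a formula of Davis and Leary \cite{DL}: the $i$-th $L^2$-Betti number is the reduced Betti number of the defining flag complex in degree $i-1$.
For Coxeter groups much less is known, even when the nerve is a surface.
Davis and Okun \cite{DO}*{Conjecture 11.5.1} conjectured that a right-angled Coxeter group whose nerve is a closed orientable surface of genus $g$ has second $L^2$-Betti number $g$, and that its other $L^2$-Betti numbers vanish.

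For torsion-free groups, the Atiyah conjecture turns $L^2$-Betti numbers into dimensions over a skew field.
For the groups considered here this description makes sense in every characteristic.

\begin{definition}\label{def:betti}
Let $\FF$ be a field and $\Gamma$ a bi-ordered group.
Let $\FF((\Gamma))$ be the Malcev--Neumann skew field of formal series with well-ordered support, and let $D_{\FF\Gamma}$ be the skew subfield generated by $\FF\Gamma$.
For a free simplicial $\Gamma$-complex $X$ and a left $\FF\Gamma$-module $V$, we write $H^*_\Gamma(X;V)$ for the cohomology of $\Hom_{\FF\Gamma}(C_*(X;\FF),V)$.

Suppose that $G$ acts properly and cocompactly on a simplicial complex $X$, and that $\Gamma\le G$ is a residually torsion-free nilpotent subgroup of finite index.
Then $\Gamma$ is bi-orderable and acts freely, and we put
\begin{equation*}
b_i^{(2)}(X;\FF):=\frac{1}{[G:\Gamma]}\,\dim_{D_{\FF\Gamma}}H^i_\Gamma(X;D_{\FF\Gamma}).
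\end{equation*}
For a finitely generated Coxeter group $W$, we write $b_i^{(2)}(W;\FF)$ when $X$ is the Davis complex.
\end{definition}

Davis and Okun proved their conjecture for the sphere \cite{DO}.
Avramidi, Okun and Schreve \cite{AOS26} recently settled the torus, and also the projective plane.
They work over $\FF_2$, contract edges, and analyze the minimal flag triangulations which remain.
The higher genus case was left open.
The difficulty is that the Davis complex is then not a manifold.

We will use the following results.
\begin{enumerate}
\item\label{item:hughes}
By a theorem of Hughes \cite{Hughes}, the skew field $D_{\FF\Gamma}$ does not depend on the bi-order, up to an isomorphism which is the identity on $\FF\Gamma$.
\item\label{item:inf}
Residually torsion-free nilpotent groups satisfy the strong Atiyah conjecture \cite{Schick}, and $b_i^{(2)}(X;\QQ)$ is the ordinary $L^2$-Betti number $b_i^{(2)}(X)$.
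For every field $\FF$, the number $b_i^{(2)}(X;\FF)$ does not depend on $\Gamma$, and
\begin{equation}\label{eq:inf}
b_i^{(2)}(X;\FF)=\inf_{\Gamma'}\frac{\dim_\FF H_i(\Gamma'\backslash X;\FF)}{[G:\Gamma']},
\end{equation}
where $\Gamma'$ runs through the subgroups of finite index of $\Gamma$.
See \cite{AOS24}*{Section 3, in particular Lemma 3.3 and Theorem 3.6}.
It follows that
\begin{equation}\label{eq:compare}
b_i^{(2)}(X)\le b_i^{(2)}(X;\FF_2).
\end{equation}
\item\label{item:groups}
Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}.
They are also \emph{poly-free}, that is, they have a finite subnormal series whose quotients are free groups of arbitrary rank.
Indeed, the kernel of the retraction which kills one generator acts freely on the Bass--Serre tree of the corresponding HNN-extension.
Both properties pass to subgroups.
Every finitely generated Coxeter group has a subgroup of finite index which embeds in a right-angled Artin group \cite{HW}.
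In the right-angled case one can take the commutator subgroup \cite{LOS}.
\end{enumerate}

Our first main result is a general vanishing theorem.

\begin{theorem}\label{theo:vanishing}
Let $G$ have a subgroup of finite index which is poly-free and residually torsion-free nilpotent, for example a subgroup of a right-angled Artin group.
Let $G$ act properly and cocompactly on a simplicial complex $X$, and suppose that
\begin{equation*}
H^j_c(X;\FF_2)=0\qquad\text{for all } j\le 2k.
\end{equation*}
Then $b_i^{(2)}(X;\FF_2)=0$ and $b_i^{(2)}(X)=0$ for all $i\le k$.

In particular, if $G$ is virtually a duality group of dimension $n$ with a finite classifying space, then $b_i^{(2)}(G)=0$ for $i<n/2$.
\end{theorem}

No manifold structure or self-duality is assumed, and $X$ need not be contractible.
Products of hyperbolic surfaces show that the range is sharp.
The analogous statement for $b_i^{(2)}(X;\FF_p)$ is false for odd $p$, see \cites{AOS21,AOS26}.
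When $X$ is a contractible manifold, the theorem specializes to the Singer conjecture for the groups in question.
Our concern here is with singular spaces, for which it leads to the second main result.

Recall that the \emph{nerve} of a Coxeter system $(W,S)$ is the simplicial complex $L$ whose simplices are the subsets of $S$ generating finite subgroups.
For a simplex $\sigma$, let $L-\sigma$ be the full subcomplex on $S\setminus\sigma$.

\begin{theorem}\label{theo:coxeter}
Let $W$ be a finitely generated Coxeter group with nerve $L\ne\emptyset$, and put $\beta_j:=\dim\widetilde H^j(L;\FF_2)$.
\begin{enumerate}[(a)]
\item\label{item:general}
Let $k\ge1$.
Suppose that $\widetilde H^j(L;\FF_2)\to\widetilde H^j(L-\sigma;\FF_2)$ is an isomorphism for all simplices $\sigma$ and all $j<2k$.
Then $b_i^{(2)}(W;\FF_2)=\beta_{i-1}$ for $i\le k$.
\item\label{item:manifold}
Suppose that $L$ is a closed connected $\FF_2$-homology manifold of dimension $n-1\ge1$.
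Then
\begin{equation*}
b_i^{(2)}(W;\FF_2)=
\begin{cases}
\beta_{i-1}&\text{if } i<n/2,\\
\frac12\beta_{i-1}&\text{if } i=(n+1)/2,\\
0&\text{if } i>(n+1)/2.
\end{cases}
\end{equation*}
If $n$ is even, the remaining number $b_{n/2}^{(2)}(W;\FF_2)$ is determined by the Euler characteristic of $W$, and it is at least $\beta_{n/2-1}$.
\item\label{item:rational}
The same conclusions hold for the ordinary $L^2$-Betti numbers of $W$, provided that $H_j(L;\ZZ)$ has no $2$-torsion for $j<k$ in case (\ref{item:general}), and for $j<\lfloor n/2\rfloor$ in case (\ref{item:manifold}).
\end{enumerate}
\end{theorem}

For $n=3$ the condition in (\ref{item:rational}) is always satisfied.
So we obtain the Davis--Okun conjecture, without assuming right angles or orientability.

\begin{corollary}\label{cor:surface}
If the nerve $L$ of a Coxeter group $W$ is a closed connected surface, then $b_2^{(2)}(W)=1-\chi(L)/2$ and $b_i^{(2)}(W)=0$ for $i\ne2$.
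\end{corollary}

For even $n$ we obtain a form of the Charney--Davis inequality \cite{CD} for arbitrary flag manifolds.

\begin{corollary}\label{cor:flag}
Let $L$ be a flag triangulation of a closed connected $\FF_2$-homology manifold of dimension $2m-1$.
Then
\begin{equation*}
(-1)^m\sum_{\sigma}\Bigl(-\frac12\Bigr)^{|\sigma|}\ \ge\ \sum_{j=1}^{m-1}(-1)^{m-1-j}\beta_j,
\end{equation*}
where $\sigma$ runs through the simplices of $L$, including the empty one.
\end{corollary}

For a flag $3$-manifold with $f_0$ vertices and $f_1$ edges this reads $f_1-5f_0+16\ge16\beta_1$.
That inequality was conjectured, for Betti numbers over any field, in \cite{BOWWZZ}.

To prove the theorems, we show that the tensor square of $D_{\FF\Gamma}$ is a flat $\FF\Gamma$-module, although $D_{\FF\Gamma}$ itself usually is not.
Cohomology with coefficients in the tensor square is then computed by cohomology with compact supports.
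In characteristic $2$, a class of degree $k$ can be recovered from its square, which has degree $2k$.

This last step is the classical construction behind Steenrod's squares \cite{Steenrod}, applied with local coefficients.
The same passage from a module to the Tate cohomology of its tensor square is used in Smith theory, see for example \cite{Treumann}.
Detecting classes below the middle dimension by their squares in characteristic $2$ is also the idea of the proof of the $g$-conjecture by Papadakis and Petrotou \cite{PP}.
The suggestion to work over $\FF_2$ is due to Avramidi, Okun and Schreve.
For a free group $\Gamma$, the vanishing of $\Tor_1^{\FF\Gamma}(D_{\FF\Gamma},D_{\FF\Gamma})$, a special case of the flatness, is known from \cite{BD}.

We begin with the flatness.
This is the only place where poly-freeness is needed, and we do not know whether that hypothesis can be dropped.
Unadorned tensor products are taken over the ground field and carry the diagonal action.

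\begin{proposition}\label{prop:flat}
Let $\Gamma$ be bi-orderable and poly-free, and put $D:=D_{\FF\Gamma}$.
Then $D\otimes D$ is a flat left $\FF\Gamma$-module.
\end{proposition}
\begin{proof}
We regard left modules as right modules by means of $g\mapsto g^{-1}$.
Then $\Tor_i^{\FF\Gamma}(C,D\otimes D)=H_i(\Gamma;C\otimes D\otimes D)$.
We show that these groups vanish for all $\FF\Gamma$-modules $C$ and all $i>0$, by induction on the length of a poly-free series.
The trivial group needs no argument.

Let $N\lhd\Gamma$ be poly-free of smaller length, with $F:=\Gamma/N$ free.
The skew subfield $E\subset D$ generated by $\FF N$ is $D_{\FF N}$.
Since $D$ is a left vector space over $E$, the $N$-module $C\otimes D\otimes D$ is a direct sum of copies of $C\otimes E\otimes E$.
By induction its higher $N$-homology vanishes.
The Lyndon--Hochschild--Serre spectral sequence gives
\begin{equation*}
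H_i(\Gamma;C\otimes D\otimes D)=H_i(F;Q),\qquad Q:=(C\otimes D\otimes D)_N .
\end{equation*}
As $F$ is free, it remains to show that $H_1(F;Q)=0$.
We do this by embedding $Q$ in a product of induced modules.

Conjugation by $\Gamma$ preserves $E$.
For $f\in F$ put $E_f:=\tilde fE=E\tilde f\subset D$, where $\tilde f\in\Gamma$ is any lift of $f$.
Choose a bi-order on $F$, and restrict a bi-order of $\Gamma$ to $N$.
Combining them lexicographically, with $N$ convex, gives a bi-order on $\Gamma$.
In the corresponding skew field $\FF((\Gamma))$, consider the series $\sum_{f\in F}e_f$ with $e_f\in E_f$ for which $\{f\mid e_f\ne0\}$ is well-ordered.
They form the Malcev--Neumann skew field of the crossed product of $E$ and $F$.
This skew field contains $\FF\Gamma$, and therefore it contains $D$.
By the theorem of Hughes, the same holds when we reverse the order of $F$.
Thus we get two injections
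\begin{equation*}
\epsilon_+,\ \epsilon_-\colon D\to\prod_{f\in F}E_f
\end{equation*}
which are left $E$-linear and $\Gamma$-equivariant.
For $d\in D$, the support of $\epsilon_+(d)$ is well-ordered, and the support of $\epsilon_-(d)$ is well-ordered for the reverse order.

Put $P_{f,f'}:=(C\otimes E_f\otimes E_{f'})_N$.
An element $h\in F$ maps $P_{f,f'}$ isomorphically onto $P_{hf,hf'}$, and $1\otimes\epsilon_+\otimes\epsilon_-$ induces an $F$-equivariant map
\begin{equation*}
\Phi\colon Q\to\prod_{f,f'\in F}P_{f,f'} .
\end{equation*}
We claim that $\Phi$ is injective.
For an $\FF N$-module $B$ and a left $E$-module $V$ we have $(B\otimes V)_N=(B\otimes_{\FF N}E)\otimes_EV$.
Since $B\otimes_{\FF N}E$ is a vector space over $E$, this functor of $V$ is a direct sum of copies of the identity functor.
Hence either of $\epsilon_\pm$ induces an injection
\begin{equation*}
(B\otimes D)_N\to\prod_{f\in F}(B\otimes E_f)_N .
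\end{equation*}
Apply this first to $\epsilon_-$ with $B=C\otimes D$, and then, for each $f'$, to $\epsilon_+$ with $B=C\otimes E_{f'}$.
The composite is $\Phi$, which proves the claim.

An element $q\in Q$ is a finite sum of elementary tensors.
So $\Phi(q)$ is supported in a set $A\times A'$, where $A\subset F$ is well-ordered and $A'\subset F$ is well-ordered for the reverse order.
For $x\in F$, the set $A\cap A'x^{-1}$ is well-ordered for both orders, and hence is finite.
In other words, the orbit $\{(f,fx)\mid f\in F\}$ meets the support of $\Phi(q)$ in a finite set.
Therefore $\Phi$ embeds $Q$ in
\begin{equation*}
\prod_{x\in F}I_x,\qquad I_x:=\bigoplus_{f\in F}P_{f,fx}.
\end{equation*}
Each $I_x$ is induced from the trivial subgroup, so $H_1(F;I_x)=0$.

Finally, let $\mathcal B$ be a basis of $F$.
For any $F$-module $V$, the group $H_1(F;V)$ is the kernel of the map $\bigoplus_{b\in\mathcal B}V\to V$, $(v_b)\mapsto\sum_b(b-1)v_b$.
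An element of this kernel for $V=Q$ has zero image for each $V=I_x$, and so it is zero.
\end{proof}

From now on the ground field is $\FF_2$, unless another one is indicated.
The next proposition holds for every group.

\begin{proposition}\label{prop:square}
Let $Y\subset X$ be free simplicial $\Gamma$-complexes, let $V$ be an $\FF_2\Gamma$-module, and let $k\ge0$.
Assume the following:
\begin{itemize}
\item $H^j_\Gamma(Y;V\otimes V)=0$ for $j<2k$,
\item the restriction $H^{2k}_\Gamma(X;V\otimes V)\to H^{2k}_\Gamma(Y;V\otimes V)$ is zero.
\end{itemize}
Then $H^j_\Gamma(Y;V)=0$ for $j<k$, and the restriction $H^k_\Gamma(X;V)\to H^k_\Gamma(Y;V)$ is zero.
\end{proposition}
\begin{proof}
We use induction on $k$.
For $j<k$, the induction hypothesis for the pair $Y\subset Y$ shows that $H^j_\Gamma(Y;V)=0$.
It remains to prove the assertion in degree $k$.

Let $T$ denote the interchange of the two factors of a tensor square.
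In $V\otimes V$ put $Z:=\ker(1+T)$ and $B:=\im(1+T)$.
The map $v\mapsto v\otimes v$ is additive modulo $B$.
By choosing a basis of $V$, one sees that it induces an isomorphism of $\Gamma$-modules $V\cong Z/B$.
So we have exact sequences
\begin{equation*}
0\to Z\to V\otimes V\xrightarrow{1+T}B\to0,\qquad 0\to B\to Z\to V\to0 .
\end{equation*}
Suppose that $j<k$ and $H^{j-1}_\Gamma(Y;B)=0$.
The first sequence gives $H^j_\Gamma(Y;Z)=0$.
Since $H^{j-1}_\Gamma(Y;V)=0$, the second then gives $H^j_\Gamma(Y;B)=0$.
Starting with $j=0$, we conclude that $H^{k-1}_\Gamma(Y;B)=0$.
Therefore
\begin{equation}\label{eq:injective}
H^k_\Gamma(Y;Z)\to H^k_\Gamma(Y;V\otimes V)\quad\text{is injective.}
\end{equation}

After barycentric subdivision, the vertices of each simplex of $X$ are ordered, compatibly with faces and with the action.
Steenrod's cup-$j$ products \cite{Steenrod} are dual to natural, hence equivariant, maps $\Delta_j\colon C_*(X)\to C_*(X)\otimes C_*(X)$ of degree $j$.
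They satisfy
\begin{equation*}
\partial\Delta_j+\Delta_j\partial=(1+T)\Delta_{j-1},\qquad \Delta_{-1}=0,
\end{equation*}
and $\Delta_k(\sigma)=\sigma\otimes\sigma$ for each $k$-simplex $\sigma$.

Let $u\colon C_k(X)\to V$ be an equivariant cocycle, extended by zero to the other degrees.
Then $a_j:=(u\otimes u)\circ\Delta_j$ is an equivariant cochain of degree $2k-j$ with values in $V\otimes V$.
Since $(u\otimes u)\circ\partial=0$ and $(u\otimes u)\circ T=T\circ(u\otimes u)$, we have
\begin{equation*}
\delta a_0=0,\qquad \delta a_j=(1+T)a_{j-1},\qquad a_k(\sigma)=u(\sigma)\otimes u(\sigma).
\end{equation*}

Now restrict to $Y$ and put $c_{-1}:=0$.
For $j=0,\dots,k$ we construct equivariant cochains $c_j$ on $Y$, with values in $V\otimes V$, such that
\begin{equation*}
a_j+(1+T)c_{j-1}=\delta c_j .
\end{equation*}
For $j=0$ this is possible by the second assumption, because $a_0$ is a cocycle on $X$.
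For $j\ge1$ the coboundary of the left hand side is
\begin{equation*}
(1+T)(a_{j-1}+\delta c_{j-1})=(1+T)^2c_{j-2}=0 .
\end{equation*}
Its degree is less than $2k$, so $c_j$ exists by the first assumption.

The cocycle $z:=a_k+(1+T)c_{k-1}$ takes values in $Z$, and its image in $Z/B\cong V$ is $u|_Y$.
It is a coboundary with coefficients in $V\otimes V$.
By \eqref{eq:injective} it is a coboundary with coefficients in $Z$.
Hence $u|_Y$ is a coboundary.
\end{proof}

The two propositions combine to give a relative version of Theorem \ref{theo:vanishing}.
It is this version which handles surfaces.

\begin{proposition}\label{prop:relative}
Let $\Gamma$ be bi-orderable and poly-free, put $D:=D_{\FF_2\Gamma}$, and let $Y\subset X$ be free cocompact simplicial $\Gamma$-complexes.
Suppose that $H^j_c(Y)=0$ for $j<2k$, and that $H^{2k}_c(X)\to H^{2k}_c(Y)$ is zero.
Then $H^j_\Gamma(Y;D)=0$ for $j<k$, and $H^k_\Gamma(X;D)\to H^k_\Gamma(Y;D)$ is zero.
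\end{proposition}
\begin{proof}
The chain modules of $X$ are finitely generated and free.
So for every module $V$ we have $\Hom_{\FF_2\Gamma}(C_*(X),V)=C^*_c(X)\otimes_{\FF_2\Gamma}V$.
By Proposition \ref{prop:flat} it follows that
\begin{equation*}
H^j_\Gamma(X;D\otimes D)=H^j_c(X)\otimes_{\FF_2\Gamma}(D\otimes D).
\end{equation*}
The same holds for $Y$, compatibly with restriction.
Thus Proposition \ref{prop:square} applies with $V=D$.
\end{proof}

For Coxeter groups we apply this to the Davis complex and to the complement of the centers of its chambers.
We recall the construction, referring to \cite{Davis} for details.

\begin{definition}\label{def:davis}
Let $(W,S)$ be a Coxeter system with nerve $L\ne\emptyset$, and let $K$ be the cone on the barycentric subdivision $L'$ of $L$.
For $s\in S$, let $K_s$ be the closed star of $s$ in $L'$.
For $\sigma\subset S$, let $W_\sigma$ be the subgroup generated by $\sigma$.
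Subdivide $K$ into a collar $K_0\cong L'\times[0,1]$ of $L'$ and a smaller cone.
For $Y=K$ or $Y=K_0$ put
\begin{equation*}
\mathcal U(Y):=(W\times Y)/\sim,\qquad (w,y)\sim(ws,y)\ \text{ for } y\in K_s .
\end{equation*}
Then $\Sigma:=\mathcal U(K)$ is the Davis complex, and we put $M:=\mathcal U(K_0)$.
The group $W$ acts properly and cocompactly on both.
The complex $\Sigma$ is obtained from $M$ by attaching one cone on $L$ for each element of $W$.
\end{definition}

For $w\in W$ let $\sigma_w$ be the set of those $s\in S$ for which $ws$ is shorter than $w$.
This is a simplex of $L$, which is empty for $w=1$.
The following computation is due to Davis \cite{Davis}*{Chapter 8}.
We include the proof because we need the description of the restriction map.

\begin{proposition}\label{prop:davis}
There are isomorphisms
\begin{equation*}
H^j_c(\Sigma)\cong\bigoplus_{w\in W}\widetilde H^{j-1}(L-\sigma_w),\qquad
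H^j_c(M)\cong\bigoplus_{w\in W}H^j(L,L-\sigma_w),
\end{equation*}
under which the restriction $H^j_c(\Sigma)\to H^j_c(M)$ is the sum of the connecting homomorphisms of the pairs $(L,L-\sigma_w)$.
\end{proposition}
\begin{proof}
For a simplex $c$ of $Y$ put $S(c):=\{s\mid c\subset K_s\}$.
The simplices of $\mathcal U(Y)$ over $c$ correspond to the cosets $wW_{S(c)}$.
So a compactly supported cochain assigns to each $c$ a finitely supported function on $W$ which is constant on these cosets.

Let $\chi_w$ be the characteristic function of the finite set $wW_{\sigma_w}$, whose unique longest element is $w$.
The elements $w$ with $S(c)\subset\sigma_w$ are exactly the longest elements of the cosets of $W_{S(c)}$.
By triangularity, the corresponding $\chi_w$ form a basis of the finitely supported functions which are constant on these cosets.
The condition $S(c)\subset\sigma_w$ says that $c$ does not lie in $K^w:=\bigcup_{s\notin\sigma_w}K_s$.
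The coboundary acts on the functions by inclusion.
Hence
\begin{equation*}
C^*_c(\mathcal U(Y))=\bigoplus_{w\in W}C^*(Y,K^w)\,\chi_w
\end{equation*}
as cochain complexes, compatibly with restriction from $Y=K$ to $Y=K_0$.
Since $K$ is a cone, $K_0$ retracts by deformation to $L'$, and $K^w$ retracts by deformation to $L-\sigma_w$, the assertion follows.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{theo:vanishing}]
Let $\Gamma\le G$ be poly-free, residually torsion-free nilpotent and of finite index.
Proposition \ref{prop:relative} with $Y=X$ shows that $H^i_\Gamma(X;D)=0$ for $i\le k$.
The statement for ordinary $L^2$-Betti numbers follows from \eqref{eq:compare}.
For the last assertion, pass to a subgroup of finite index which is a duality group with a finite classifying space, and let $X$ be the universal covering of that space.
Then $H^j_c(X;\FF_2)=0$ for $j<n$.
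\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:coxeter}]
By item \ref{item:groups} above, $W$ has a poly-free, residually torsion-free nilpotent subgroup $\Gamma$ of finite index.
For any field $\FF$ we have the exact sequence
\begin{equation}\label{eq:les}
H^{i-1}_\Gamma(M)\to H^i_\Gamma(\Sigma,M)\to H^i_\Gamma(\Sigma)\to H^i_\Gamma(M)
\end{equation}
with coefficients in $D_{\FF\Gamma}$.
By excision, its second term has dimension $[W:\Gamma]\cdot\dim\widetilde H^{i-1}(L;\FF)$.

(\ref{item:general})
The hypothesis gives $H^j(L,L-\sigma)=0$ for $j<2k$.
It also shows that the connecting homomorphism $\widetilde H^{2k-1}(L-\sigma)\to H^{2k}(L,L-\sigma)$ is zero.
By Proposition \ref{prop:davis}, we can therefore apply Proposition \ref{prop:relative} to $M\subset\Sigma$.
So for $\FF=\FF_2$ and $i\le k$, the first term and the last map of \eqref{eq:les} vanish.
This proves (\ref{item:general}).

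(\ref{item:manifold})
Put $m:=\lfloor n/2\rfloor$.
For a non-empty simplex $\sigma$, the complement of $\sigma$ in $L$ retracts by deformation to $L-\sigma$.
Duality in $L$ gives $H^j(L,L-\sigma)\cong H_{n-1-j}(\sigma)$.
This group vanishes for $j\ne n-1$, and it maps isomorphically to $H^{n-1}(L)$ for $j=n-1$.
So the hypothesis of (\ref{item:general}) holds whenever $2k<n$.
Together with $b_0^{(2)}(W;\FF_2)=0$, which holds because $W$ is infinite, this gives the formula for $i<n/2$.

Proposition \ref{prop:davis} also shows that $H^j_c(M)=0$ for $j\le n-2$.
By Theorem \ref{theo:vanishing},
\begin{equation}\label{eq:M}
b_j^{(2)}(M;\FF_2)=0\qquad\text{for } j<m.
\end{equation}
By \eqref{eq:les} it follows that $b_m^{(2)}(W;\FF_2)\ge\beta_{m-1}$.

Away from the cone points of its chambers, $\Sigma$ is locally a product of $\mathbb R^{|\sigma|}$ and the cone on the link in $L$ of a non-empty simplex $\sigma$.
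So for each $\Gamma'\le\Gamma$ of finite index, $M':=\Gamma'\backslash M$ is a compact $\FF_2$-homology manifold of dimension $n$.
Its boundary consists of $[W:\Gamma']$ copies of $L$, and $\Gamma'\backslash\Sigma$ is obtained by coning off each of them.
For $i\ge1$ we get an injection
\begin{equation*}
H_i(\Gamma'\backslash\Sigma)\hookrightarrow H_i(M',\partial M')\cong H^{n-i}(M').
\end{equation*}
By \eqref{eq:inf}, this implies $b_i^{(2)}(W;\FF_2)\le b_{n-i}^{(2)}(M;\FF_2)$.
By \eqref{eq:M}, the right hand side vanishes for $i>n-m$, that is, for $i>(n+1)/2$.

Only the degree $n-m$ is left, and it is determined by
\begin{equation}\label{eq:euler}
\sum_i(-1)^i\,b_i^{(2)}(W;\FF)=\chi(W):=\frac{\chi(\Gamma\backslash\Sigma)}{[W:\Gamma]} .
\end{equation}
This finishes the proof for even $n$.
If $n=2m+1$, then $\chi(M')=\frac12\chi(\partial M')$, and therefore $\chi(W)=1-\chi(L)/2$.
By Poincar\'e duality in $L$,
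\begin{equation*}
1-\frac{\chi(L)}2=\sum_{i\le m}(-1)^i\beta_{i-1}+(-1)^{m+1}\frac{\beta_m}2 .
\end{equation*}
Comparison with \eqref{eq:euler} gives $b_{m+1}^{(2)}(W;\FF_2)=\beta_m/2$.

(\ref{item:rational})
Put $l:=k$ in case (\ref{item:general}) and $l:=m$ in case (\ref{item:manifold}).
We have seen that $b_j^{(2)}(M;\FF_2)=0$ for $j<l$, so $b_j^{(2)}(M)=0$ for $j<l$ by \eqref{eq:compare}.
For $i\le l$, the sequence \eqref{eq:les} with $\FF=\QQ$ and the assumption on torsion give
\begin{equation*}
b_i^{(2)}(W)\ \ge\ \dim\widetilde H^{i-1}(L;\QQ)=\beta_{i-1}.
\end{equation*}
Together with \eqref{eq:compare}, this proves the assertion in case (\ref{item:general}).
In case (\ref{item:manifold}) it shows that $b_i^{(2)}(W)=b_i^{(2)}(W;\FF_2)$ for all $i\ne n-m$.
By \eqref{eq:euler}, the two numbers agree for $i=n-m$ as well.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:surface} and \ref{cor:flag}]
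For a closed connected surface we have $\beta_{-1}=\beta_0=0$ and $\beta_1=2-\chi(L)$, and $H_0(L;\ZZ)$ is torsion-free.
So Corollary \ref{cor:surface} is the case $n=3$ of Theorem \ref{theo:coxeter}(\ref{item:manifold}) and (\ref{item:rational}).

For Corollary \ref{cor:flag}, let $W$ be the right-angled Coxeter group with nerve $L$.
Then $\chi(W)=\sum_\sigma(-1/2)^{|\sigma|}$.
Theorem \ref{theo:coxeter}(\ref{item:manifold}) and \eqref{eq:euler} give
\begin{equation*}
(-1)^m\chi(W)=b_m^{(2)}(W;\FF_2)+\sum_{i<m}(-1)^{m-i}\beta_{i-1}\ \ge\ \sum_{j=1}^{m-1}(-1)^{m-1-j}\beta_j .\qedhere
\end{equation*}
\end{proof}

\end{document}
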